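\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathrm F}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CI}{\mathcal I}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\veps}{\varepsilon}
\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}

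\title{The Sharp Phase Transition of Nuclear-Norm Matrix Completion\\ at Proportional Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nuclear-norm minimization recovers a low-rank matrix from Gaussian linear measurements above a sharp and explicit threshold. In matrix completion the measurements are randomly chosen entries. A sharp transition has been visible in simulations of this problem since the work of Cand\`es and Recht, but the classical guarantees lose logarithmic factors and say nothing when the rank is proportional to the dimension.

We determine this transition and show that it lies exactly at the Gaussian threshold, for every aspect ratio and every proportional rank. Above the threshold, the matrix is the unique minimizer with high probability. Below it, the matrix is not a minimizer. The result holds for every deterministic matrix that is strongly incoherent, in the sense of Cand\`es and Tao, with a polylogarithmic parameter. It therefore covers the random orthogonal model and products of Gaussian factors. We also show that sampling is well conditioned on the tangent space as soon as the number of observations exceeds the number of degrees of freedom by any fixed factor larger than one.

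The proof constructs an approximate fixed point of a message passing recursion with a spectral denoiser, as a polynomial of degree $O(\log\log d)$ in the sampling mask. We establish its Gaussian state evolution row by row, and then turn it into an exact dual certificate or an exact descent direction.
\end{abstract}

\tableofcontents

\section{Introduction}

For Gaussian sensing, approximate message passing (AMP) and conic integral geometry give the exact number of measurements that a convex program needs \cite{DMM,ALMT}. Universality theory asks which other sensing models obey the same formulas. Nguyen, Lu, and Sen \cite{NLS} recently treated a model with strongly dependent entries. They proved that AMP with smooth spectral denoisers follows its Gaussian state evolution, for a fixed number of iterations, when the sensing matrices are centered rank-one matrices built from Gaussian vectors.

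We study the rank-one model that has received the most attention and contains the least randomness. In \emph{matrix completion}, each sensing matrix is the outer product of two coordinate vectors. One observes a rank-$r$ matrix $M\in\R^{d_1\times d_2}$ on a random set $\Omega$ of entries and solves
\begin{equation}\label{eq:nnm}
\text{minimize }\ \|X\|_*\qquad\text{subject to }\ X_e=M_e\quad\text{for all }e\in\Omega .
\end{equation}
Cand\`es and Recht \cite{CR} proved the first recovery guarantee for this program. They also plotted its success probability against the rank and the fraction of observed entries, and found a sharp boundary. Their theorem and its successors do not locate that boundary. For $d_1,d_2\asymp d$, they require at least a multiple of $rd\log d$ observations, which is more than the number of entries when $r\asymp d$.

If the entries are replaced by independent Gaussian measurements, the transition is known. It occurs at $\delta_*d_1d_2$ measurements, where $\delta_*$ is the Marchenko--Pastur integral \eqref{eq:threshold} below \cite{DGM,ALMT}. Our main result (Theorem~\ref{thm:main}) is that matrix completion has the same threshold:
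\[
\text{\eqref{eq:nnm} recovers $M$ exactly if }\ \frac{|\Omega|}{d_1d_2}\ge\delta_*+\veps,
\qquad\text{and fails if }\ \frac{|\Omega|}{d_1d_2}\le\delta_*-\veps .
\]
Both statements hold with high probability over $\Omega$ alone, for any strongly incoherent $M$ of proportional rank.

Two difficulties separate this problem from the setting of \cite{NLS}. First, a coordinate measurement cannot be exchanged for a Gaussian one. The sampling operator is an orthogonal projection, whereas the Gram operator of Gaussian sensing has a Marchenko--Pastur spectrum, so one and the same iteration behaves differently in the two models. Second, exact recovery is not a statement about normalized traces. It requires a dual certificate that satisfies $\Theta(d^2)$ linear equations exactly and has no outlying singular value. The usual passage from approximate to exact recovery uses a restricted isometry property. That property fails here, because the kernel of the sampling operator contains rank-one matrices.

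To handle the first difficulty, we use an AMP recursion without memory terms, in which the centered mask acts by entrywise multiplication. Its fixed points yield dual certificates and descent directions. We solve the fixed-point equation as a power series in the mask. The energy at degree $n$ is the probability that a subcritical branching process has $n$ individuals, so $O(\log\log d)$ terms give inverse polylogarithmic accuracy. At this degree, a direct count of walks controls every row and column. To handle the second difficulty, we show that an error with small rows and columns can be removed exactly, using an arbitrarily small fraction of additional observations.

\subsection{Related Work}

\paragraph{Matrix completion.}
The guarantee of \cite{CR} was improved by Cand\`es and Tao \cite{CT}, Gross \cite{Gross}, Recht \cite{Recht}, Chen \cite{Chen}, and Ding and Chen \cite{DC}. These results apply to small ranks, where a logarithmic factor is necessary \cite{CT}. To our knowledge, the sharp threshold was not previously known at any proportional rank. We use the certificate criterion of \cite{CR} and the incoherence condition of \cite{CT}. Both papers expand a least-squares certificate in powers of the mask, and our series is a nonlinear version of theirs. Two of our correction steps are steps of Gross's golfing scheme. Krahmer and St\"oger \cite{KS} showed that sampling is poorly conditioned on the descent cone, which is another form of the second difficulty above.

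\paragraph{Gaussian thresholds and their universality.}
Recht, Fazel, and Parrilo \cite{RFP} initiated the analysis of Gaussian matrix sensing. Donoho, Gavish, and Montanari \cite{DGM} found that its transition matches the minimax risk of singular-value soft thresholding, and Amelunxen, Lotz, McCoy, and Tropp \cite{ALMT} proved that the transition is sharp. Oymak and Tropp \cite{OT} extended such thresholds to sensing operators with independent entries. Among semidefinite programs with Gaussian rank-one constraints, the threshold for ellipsoid fitting was recently established in \cite{MW,CPTX,KoS}. The proof in \cite{CPTX} is the closest of these to ours, since it also analyzes explicit witnesses through diagram expansions.

\paragraph{Universality of AMP.}
Divergence-free denoisers come from orthogonal AMP \cite{MP}, and were applied to rank minimization in \cite{TARM}. Dudeja, Lu, and Sen \cite{DLS,DSL} proved universality for semi-random operators with separable nonlinearities. Spectral denoisers were treated for operators with independent entries in \cite{LWF}, and for Gaussian rank-one sensing in \cite{NLS}. These results do not cover entrywise sampling with a spectral denoiser.

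\paragraph{Diagram expansions and random projections.}
Tree and Fourier expansions of AMP appear in \cite{BLM,JP}. The dominance of non-crossing, or cactus, diagrams is a basic idea of traffic probability. Gorini, Jones, Kunisky, and Pesenti \cite{GJKP} developed it for deterministic matrices, and Lemma~\ref{lem:walk} is an elementary estimate of this kind. The link between Marchenko--Pastur polynomials and non-backtracking walks is used in \cite{FS}. Section~\ref{sec:inj} starts from a free-probability calculation for products of projections, as in \cite{Kun}.

\subsection{Organization}

Section~\ref{sec:model} states the results, and Section~\ref{sec:roadmap} derives the main theorem from three ingredients. Section~\ref{sec:wick} proves a Wick rule for polynomials in the mask, which Section~\ref{sec:fp} uses to construct the fixed point. Section~\ref{sec:inj} proves injectivity on the tangent space. Section~\ref{sec:exact} makes the certificate exact. Section~\ref{sec:disc} lists what remains open, and Appendix~\ref{app} contains an inequality for orthogonal polynomials.

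\section{Model and Main Results}\label{sec:model}

\paragraph{Notation.}
We write $\|\cdot\|_\op$, $\|\cdot\|_\F$, and $\|\cdot\|_*$ for the operator, Frobenius, and nuclear norms. The largest absolute entry of $X$ is $\|X\|_{\max}$, and the largest Euclidean norm of a row \emph{or column} is $\|X\|_{2,\infty}$. The entrywise product is $X\circ Y$, and $\langle X,Y\rangle=\Tr(XY^\top)$. If $g(0)=0$, then $g(X)$ is obtained by applying $g$ to the singular values of $X$. Constants $C,c>0$ do not depend on the dimension or on matrix indices, and may change from line to line. ``With high probability'' means with probability tending to one.

\subsection{Observation Model}

Let $M=U\Sigma V^\top\in\R^{d_1\times d_2}$ be a deterministic matrix of rank $r$, with $\Sigma$ of size $r\times r$. Set
\[
P_1=UU^\top,\qquad P_2=VV^\top,\qquad Q_i=I-P_i,\qquad E=UV^\top,\qquad X_\perp=Q_1XQ_2 .
\]
The tangent space at $M$ is $T=\{X:X_\perp=0\}$, and $\Pi X=X-X_\perp$ is the orthogonal projection onto it. We use the parameters
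\[
d=\sqrt{d_1d_2},\quad \kappa_i=\frac{d_i}d,\quad \rho=\frac rd,\quad \alpha_i=\kappa_i-\rho,\quad \omega=\alpha_1\alpha_2,\quad \tau=1-\omega=\frac{r(d_1+d_2-r)}{d_1d_2}.
\]
Thus $\kappa_1\kappa_2=1$, and $\tau$ is the number of degrees of freedom per entry. We consider a sequence of matrices with $d\to\infty$.

\begin{assumption}[Proportional rank]\label{ass:prop}
The parameters $\rho,\alpha_1,\alpha_2$ converge to positive finite limits.
\end{assumption}

\begin{assumption}[Strong incoherence]\label{ass:inc}
For some constant $C_0$ and $\mu=(\log d)^{C_0}$,
\[
\Big\|P_1-\frac r{d_1}I\Big\|_{\max},\quad \Big\|P_2-\frac r{d_2}I\Big\|_{\max},\quad \|E\|_{\max}\ \le\ \frac{\mu}{\sqrt d}.
\]
\end{assumption}

A random set $\Omega$ has \emph{density} $\delta$ if it contains each entry independently with probability $\delta$. The projection $\CP_\Omega$ sets the entries outside $\Omega$ to zero.

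\subsection{The Gaussian Threshold}

Put $s_\pm=|\sqrt{\alpha_1}\pm\sqrt{\alpha_2}|$ and
\[
\nu(\mathrm ds)=\frac{\sqrt{(s_+^2-s^2)(s^2-s_-^2)}}{\pi s}\,\mathbf 1_{[s_-,s_+]}(s)\,\mathrm ds,\qquad\text{so that }\ \int s^2\,\mathrm d\nu=\omega .
\]
If $G$ has independent $\CN(0,1/d)$ entries, then $\nu$ is the Marchenko--Pastur approximation to $d^{-1}$ times the counting measure of the nonzero singular values of $G_\perp$. Define
\begin{equation}\label{eq:threshold}
\delta_*=\lim_{d\to\infty}\ \min_{\lambda\ge0}\Big\{\tau+\rho\lambda^2+\int(s-\lambda)_+^2\,\nu(\mathrm ds)\Big\}.
\end{equation}
The limit only replaces $\rho,\alpha_1,\alpha_2$ by their limiting values. The number $\delta_*$ is the normalized statistical dimension of the descent cone of the nuclear norm at $M$, and hence the threshold for Gaussian measurements \cite{ALMT}. At the limiting parameters, the minimizer $\lambda_*$ is the unique solution in $(0,s_+)$ of
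\begin{equation}\label{eq:foc}
\rho\lambda_*=\int(s-\lambda_*)_+\,\mathrm d\nu .
\end{equation}
Comparison with $\lambda=0$ and $\lambda=s_+$ gives $\lim\tau<\delta_*<\min\{1,3\lim\tau\}$.

\subsection{Main Universality Result}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:prop} and \ref{ass:inc} hold, and let $\Omega$ have fixed density $\delta\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item If $\delta>\delta_*$, then with high probability $M$ is the unique solution of \eqref{eq:nnm}.
\item If $\delta<\delta_*$, then with high probability some matrix agrees with $M$ on $\Omega$ and has strictly smaller nuclear norm.
\end{enumerate}
\end{theorem}

No condition is placed on the nonzero singular values of $M$. Three observations per degree of freedom always suffice. For square matrices the factor three is approached as the rank ratio tends to zero, since then $\lambda_*\to2$.

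\begin{corollary}\label{cor:haar}
Let Assumption~\ref{ass:prop} hold. Suppose that $U,V$ are independent and Haar distributed, or that $M=G_1G_2^\top$ for independent standard Gaussian matrices $G_i\in\R^{d_i\times r}$. Let $\Omega$ be an independent, uniformly chosen set of $n$ entries, with $n/(d_1d_2)\to\delta$. Then the probability that \eqref{eq:nnm} recovers $M$ tends to one if $\delta>\delta_*$, and to zero if $\delta<\delta_*$.
\end{corollary}

\begin{proof}
The Gaussian product is orthogonally invariant on both sides, so $(P_1,P_2,E)$ has the same law in the two cases. Concentration on the orthogonal group gives Assumption~\ref{ass:inc} with $C_0=1$, with high probability; see \cite{CR,CT}. Recovery is monotone in $\Omega$. Finally, $\Omega$ can be coupled to lie, with high probability, between random sets of densities $\delta-\veps$ and $\delta+\veps$.
\end{proof}

The proof also identifies when sampling becomes well conditioned on the tangent space. The condition below is sharp, because $\dim T=\tau d_1d_2$.

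\begin{theorem}\label{thm:inj}
Let Assumptions~\ref{ass:prop} and \ref{ass:inc} hold, and let $\Omega$ have fixed density $\delta>\lim\tau$. There is $c>0$ such that, with high probability, $\|\CP_\Omega Z\|_\F\ge c\|Z\|_\F$ for all $Z\in T$.
\end{theorem}

\subsection{State Evolution at a Fixed Point}\label{sec:se}

Fix $s_0>\lim s_+$. Let $\lambda>0$ be a number and $f$ an odd polynomial, neither depending on $d$. We call $(\lambda,f)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
0\le f'\le1\ \text{ and }\ |f|<\lambda\ \text{ on }[-s_0,s_0],
\qquad
\lim_{d\to\infty}\Big(\int(s-f(s))\,\mathrm d\nu-\rho\lambda\Big)<0 .
\end{equation}
For such a pair, and for $\Omega$ of density $\delta$, set
\[
b=\int sf(s)\,\mathrm d\nu,\qquad
\sigma^2=\rho\lambda^2+\int f^2\,\mathrm d\nu-b^2,\qquad
\bar f=f\,\mathbf 1_{[0,s_0]},\qquad
\xi_e=\frac{\mathbf 1_{\{e\in\Omega\}}-\delta}{\sqrt{\delta(1-\delta)}} .
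\]
We have $0\le b\le\omega<1$, and $\sigma^2\ge\rho\lambda^2$ by Cauchy--Schwarz. The AMP recursion of interest is
\[
A^{t+1}=\sigma^{-1}\,\xi\circ\big(\lambda E+\bar f(A^t_\perp)-bA^t\big).
\]
At a Gaussian input $G$, subtracting $bG$ makes the denoiser asymptotically divergence-free, and dividing by $\sigma$ preserves the variance. The recursion uses $U$ and $V$, so it is a device for the proof and not an estimator.

\begin{theorem}\label{thm:fp}
Let Assumptions~\ref{ass:prop} and \ref{ass:inc} hold, let $(\lambda,f)$ be admissible, and let the density of $\Omega$ stay in a compact subset of $(0,1)$. Fix $C_1>0$ and put $\eta=(\log d)^{-C_1}$. There is a matrix $A=A(\Omega)$ such that, with
\[
W=\bar f(A_\perp),\qquad H=\lambda E+W-bA,
\]
we have, with high probability,
\begin{equation}\label{eq:fp}
\|\sigma A-\xi\circ H\|_{2,\infty}\le\eta .
\end{equation}
Moreover, in probability,
\begin{equation}\label{eq:se}
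\frac1d\langle E,A\rangle\to0,\qquad
\frac1d\|A_\perp-W\|_*-\int(s-f(s))\,\mathrm d\nu\to0 .
\end{equation}
\end{theorem}

\section{Proof Roadmap and Proof of the Main Theorem}\label{sec:roadmap}

\subsection{Proof Roadmap}

\paragraph{Optimality conditions.}
By \cite[Lemma~3.1]{CR}, $M$ is the unique solution of \eqref{eq:nnm} if $\CP_\Omega$ is injective on $T$ and there is a matrix $Y$ with
\begin{equation}\label{eq:cert}
\CP_\Omega Y=Y,\qquad \Pi Y=E,\qquad \|Y_\perp\|_\op<1 .
\end{equation}
The one-sided derivative of the nuclear norm at $M$ in direction $Z$ is $\langle E,Z\rangle+\|Z_\perp\|_*$. Hence $M$ is not a solution if this derivative is negative for some $Z$ that vanishes on $\Omega$.

\paragraph{One construction for both directions.}
The variable $\xi_e$ takes two values. At a fixed point, $\sigma A=\xi\circ H$. One linear combination of $A$ and $H$ therefore vanishes outside $\Omega$, and another vanishes on $\Omega$. We choose the density so that the first is $\lambda E+W$, a certificate, or so that the second is $A-\lambda E-W$, a descent direction. Both densities can be made arbitrarily close to $\delta_*$.

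\paragraph{Removing the error.}
A strict descent direction tolerates the error in \eqref{eq:fp}. For the certificate we need the following result, proved in Section~\ref{sec:exact}.

\begin{proposition}\label{prop:exact}
Fix $c_0,\veps\in(0,1)$. Let $\Omega_0$ be a deterministic set with $\|\CP_{\Omega_0}Z\|_\F\ge c_0\|Z\|_\F$ for all $Z\in T$. Suppose that $Y_0=E+W_0+R_0$ is supported on $\Omega_0$, where
\[
\Pi W_0=0,\qquad \|W_0\|_\op\le1-c_0,\qquad \|R_0\|_{2,\infty}\le\frac1{\mu\log^2d}.
\]
Let $\Omega_1,\Omega_2$ be independent sets of density $\veps$. Then with high probability \eqref{eq:cert} has a solution for $\Omega=\Omega_0\cup\Omega_1\cup\Omega_2$.
\end{proposition}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Choice of the denoiser.}
In this step all parameters take their limiting values. Let $f_*(s)=\operatorname{sign}(s)\min(|s|,\lambda_*)$ and $b_*=\int sf_*\,\mathrm d\nu$. By \eqref{eq:foc},
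\[
\int f_*(s)(s-f_*(s))\,\mathrm d\nu=\rho\lambda_*^2,\qquad\text{that is,}\qquad \rho\lambda_*^2+\int f_*^2\,\mathrm d\nu=b_* .
\]
Consequently $\delta_*=\tau+\rho\lambda_*^2+\int(s-f_*)^2\,\mathrm d\nu=1-b_*$.

Choose $\lambda$ slightly larger than $\lambda_*$. Approximate $\mathbf 1_{[-\lambda_*,\lambda_*]}$ in $L^1([-s_0,s_0])$ by an even polynomial with values in $[0,1]$ on this interval, and let $f$ be its odd primitive. Then $f$ is uniformly close to $f_*$ on $[-s_0,s_0]$. By \eqref{eq:foc}, the pair $(\lambda,f)$ is admissible once the approximation is good enough. In this way $(b,\sigma^2)$ can be made arbitrarily close to $(1-\delta_*,\delta_*(1-\delta_*))$. The two densities
\[
\delta_+=\frac{\sigma^2}{\sigma^2+b^2},\qquad \delta_-=\frac{(1-b)^2}{(1-b)^2+\sigma^2}
\]
are then arbitrarily close to $\delta_*$. From now on we use their finite-$d$ values.

\emph{Part (i).}
Choose $(\lambda,f)$ and $\veps>0$ so that $\lim\tau<\lim\delta_+<\delta-2\veps$. We may couple $\Omega$ to contain independent sets $\Omega_0,\Omega_1,\Omega_2$ of densities $\delta_+,\veps,\veps$. Apply Theorem~\ref{thm:fp} to $\Omega_0$ with $C_1=C_0+3$. Outside $\Omega_0$ we have $\xi_e=-\sigma/b$. Hence
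\[
Y_0=\frac1\lambda\Big(H+\frac b\sigma\,\xi\circ H\Big)=E+\frac W\lambda+R_0
\]
is supported on $\Omega_0$, and $\|R_0\|_{2,\infty}\le C\eta$ by \eqref{eq:fp}. Also $\Pi W=0$ and $\|W\|_\op\le\max_{[0,s_0]}|f|<\lambda$. Theorem~\ref{thm:inj} gives the required lower bound for $\CP_{\Omega_0}$ on $T$. Conditionally on $\Omega_0$, Proposition~\ref{prop:exact} now gives \eqref{eq:cert}.

\emph{Part (ii).}
Choose $(\lambda,f)$ so that $\lim\delta_->\delta$, and couple $\Omega$ to be contained in a set $\Omega_0$ of density $\delta_-$. Apply Theorem~\ref{thm:fp} to $\Omega_0$ with $C_1=1$. On $\Omega_0$ we have $\xi_e=\sigma/(1-b)$. Hence
\[
Z=\frac{1-b}\sigma\,\xi\circ H-H=A-\lambda E-W+R
\]
vanishes on $\Omega$, and $\|R\|_*\le d_1\|R\|_{2,\infty}\le Cd\eta$. By \eqref{eq:se},
\[
\frac1d\big(\langle E,Z\rangle+\|Z_\perp\|_*\big)=-\rho\lambda+\int(s-f(s))\,\mathrm d\nu+o_{\mathbb P}(1).
\]
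This is negative with high probability by \eqref{eq:adm}.
\end{proof}

\section{A Wick Rule for Polynomials in the Mask}\label{sec:wick}

In Sections~\ref{sec:wick}--\ref{sec:inj}, the density stays in a compact subset of $(0,1)$. The variables $\xi_e$ are then independent, uniformly bounded, centered, and of unit variance. Let
\[
D=\lceil C_2\log\log d\rceil,
\]
where the constant $C_2$ will be chosen later. The symbol $\Lambda$ denotes a factor of the form $\exp(CD^3)$. Since $\Lambda^{CD}=d^{o(1)}$, we can afford to lose such a factor in each of $O(D)$ inductive steps.

\subsection{Walk Sums}

Let $\CI_1$ and $\CI_2$ be the sets of row and column indices, regarded as disjoint. We say that an index in $\CI_i$ has type $i$. A \emph{coefficient} is a matrix of operator norm at most one that has one of the forms
\[
c'P_i+c''Q_i,\qquad c'E,\qquad c'E^\top .
\]
A product of coefficients with matching types is a coefficient. For a coefficient $B$ indexed by $\CI_i\times\CI_i$, put $\tr B=d_i^{-1}\Tr B$ and $B^\circ=B-(\tr B)I$. We call $B$ \emph{centered} if $\tr B=0$. Assumption~\ref{ass:inc} gives
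\begin{equation}\label{eq:entries}
\|B^\circ\|_{\max}\le\frac{2\mu}{\sqrt d},\qquad\text{and}\qquad |B_{xy}|\le\frac{2\mu}{\sqrt d}\quad\text{for every coefficient and all }x\ne y .
\end{equation}

Fix an index $a$ and coefficients $B_1,\dots,B_\ell$ with matching types. For a partition $\pi$ of $\{0,\dots,\ell\}$, define
\[
S(\pi)=\sum\ \prod_{t=1}^\ell(B_t)_{x_{t-1}x_t},
\]
where the sum is over sequences with $x_0=x_\ell=a$ such that $x_s=x_t$ if and only if $s\sim t$ in $\pi$. The partition is \emph{crossing} if two distinct blocks $u,v$ are visited in the order $u,v,u,v$. It has a \emph{centered loop} if $t-1\sim t$ for some $t$ with $B_t$ centered.

\begin{lemma}\label{lem:walk}
We have $|S(\pi)|\le(C\ell\mu)^\ell$. If $\pi$ is crossing or has a centered loop, then
\[
|S(\pi)|\le(C\ell\mu)^\ell d^{-1/2}.
\]
\end{lemma}

\begin{proof}
View the blocks as the vertices of a closed walk, rooted at the block of $0$. The sum is over injective labelings of the vertices. Apply the following two operations for as long as possible.
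\begin{enumerate}[label=(\alph*)]
\item If a step is a loop and is not yet frozen, write $B_{xx}=\tr B+B^\circ_{xx}$. In the first term delete the step. In the second term keep it and call it frozen.
\item Suppose that a non-root vertex $w$ is visited exactly once, by steps $u\to w\to v$ with coefficients $B,B'$. The sum over its label equals
\[
(BB')_{x_ux_v}-\sum_{w'}B_{x_ux_{w'}}B'_{x_{w'}x_v},
\]
where $w'$ runs over the other vertices of the same type as $w$. Each term is an injective walk sum with one vertex fewer.
\end{enumerate}
Operation (a) lowers the number of unfrozen steps, and (b) lowers the number of vertices. Neither raises the other count. We therefore end with at most $(2\ell+2)^\ell$ walk sums, each with a scalar factor of modulus at most one.

A terminal walk with no steps has value one. Consider a terminal walk with $\ell'\ge1$ steps and $k$ non-root vertices. Each of these vertices is visited at least twice, so $\ell'\ge2k+1$. Each step is a frozen loop or joins distinct labels. By \eqref{eq:entries}, the walk sum is at most
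\[
(Cd)^k(2\mu/\sqrt d)^{\ell'}\le(C\mu)^\ell d^{-1/2}.
\]
Both operations preserve a pattern $u,v,u,v$, and neither removes a frozen loop. Applied to a centered loop, (a) produces only the frozen term. In either case of the lemma, the walk with no steps therefore never occurs.
\end{proof}

\subsection{Patterns and Concentration}

Every function of $\Omega$ is a multilinear polynomial in $\xi$, and the products $\xi^J=\prod_{e\in J}\xi_e$ are orthonormal. We will use hypercontractivity \cite[Theorem~10.21]{OD}: a polynomial $g$ of degree at most $\ell$ satisfies
\begin{equation}\label{eq:hyper}
\|g\|_{L^m}\le C_m^\ell\|g\|_{L^2},\qquad m\ge2 .
\end{equation}
Define a bilinear product by $\xi^J\diamond\xi^{J'}=\xi^{J\cup J'}$ if $J\cap J'=\emptyset$, and $\xi^J\diamond\xi^{J'}=0$ otherwise. For matrices, $X\diamond Y$ is the matrix product computed with $\diamond$. For a $d_1\times d_2$ matrix $X$, let
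\[
(\CS X)_e=\xi_e\diamond X_e .
\]

A \emph{pattern} of length $\ell$ consists of coefficients $B_1,\dots,B_\ell$ with matching types, and a family of \emph{arcs}. An arc is an interval $[s,t]\subset[0,\ell]$ whose endpoints are positions of opposite types. Any two arcs must be nested or have disjoint interiors, so there are at most $2\ell$ of them. A labeling $x_0,\dots,x_\ell$ sends the arc $\gamma=[s,t]$ to the entry $e(\gamma)=\{x_s,x_t\}$. The matrix of the pattern is
\[
X_{xy}=\sum_{x_0=x,\,x_1,\dots,\,x_\ell=y}\ \prod_{t}(B_t)_{x_{t-1}x_t}\ \prod_\gamma\xi_{e(\gamma)}\ \mathbf 1\{\text{the entries $e(\gamma)$ are distinct}\}.
\]
Transposition reverses a pattern, and $\diamond$ concatenates patterns. The map $\CS$ adds the arc $[0,\ell]$, or gives zero if that arc is already present.

A matrix is \emph{short} if it is a linear combination of ordinary products of pattern matrices, where each product has total length $O(D^2)$ and the absolute values of the scalars sum to $e^{O(D^2)}$. For one such product, grouping the labelings by their partition gives
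\begin{equation}\label{eq:expand}
\E X_{aa}=\sum_\pi c(\pi)S(\pi),\qquad |c(\pi)|\le C^\ell .
\end{equation}
Here $c(\pi)$ is the expectation of the product of the mask variables and the indicators. Two arcs are \emph{twins} if their endpoints lie in the same two blocks of $\pi$. If $c(\pi)\ne0$, then
\begin{equation}\label{eq:twins}
\text{every arc has a twin, and twins belong to different factors of the product.}
\end{equation}
There are at most $\Lambda$ partitions. By Lemma~\ref{lem:walk}, those that are crossing or have a centered loop contribute at most $\Lambda d^{-1/2}$ in total.

\begin{lemma}\label{lem:conc}
If $X$ is short and indexed by $\CI_i\times\CI_i$, then
\[
\max_a|\E X_{aa}|\le\Lambda,\qquad \Big\|\max_a|X_{aa}-\E X_{aa}|\Big\|_{L^{20}}\le\Lambda d^{-1/5}.
\]
\end{lemma}

\begin{proof}
It suffices to treat one product. The first bound follows from \eqref{eq:expand}. Write $\operatorname{Var}X_{aa}$ as a sum over two consecutive closed walks at $a$. The covariance of their random factors depends only on the partition, and it vanishes unless the walks use a common mask variable. In that case they share an index $v$ of the type opposite to $a$. The pattern $a,v,a,v$ then makes the partition crossing. Thus $\operatorname{Var}X_{aa}\le\Lambda d^{-1/2}$. Now apply \eqref{eq:hyper} with $m=20$; the maximum over $a$ costs a factor $Cd^{1/20}$.
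\end{proof}

A squared row or column norm of a short matrix $X$ is a diagonal entry of $XX^\top$ or $X^\top X$. With high probability, all of these norms are therefore within $d^{-1/6}$ of their means.

\subsection{The Wick Rule}

A \emph{letter} is a matrix $L=\CS X$, or its transpose, where $X$ is a linear combination of $d_1\times d_2$ pattern matrices of length at most $3D$, with scalars whose absolute values sum to $e^{O(D)}$. Each pattern of a letter has an arc that spans it. A \emph{word} is an expression
\[
B_0L_1\diamond B_1L_2\diamond\cdots\diamond B_{j-1}L_jB_j,\qquad j\ge0,
\]
formed from letters and coefficients. A \emph{monomial} is an ordinary product of words. We absorb words with no letter into adjacent coefficients, so a monomial with $O(D)$ letters is short.

A family of $d_1\times d_2$ letters has \emph{covariance $\Gamma$ up to $\epsilon$} if $\Gamma$ is symmetric, $|\Gamma|\le1$, and
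\[
\big|\E(LL'^\top)_{xx}-\kappa_2\Gamma(L,L')\big|\le\epsilon,\qquad
\big|\E(L^\top L')_{yy}-\kappa_1\Gamma(L,L')\big|\le\epsilon
\]
for all $L,L'$ in the family and all $x\in\CI_1$, $y\in\CI_2$.

Let $X$ be a monomial in these letters and their transposes, indexed by $\CI_i\times\CI_i$. Consider the non-crossing pairings of its letters in which each pair joins a transposed and an untransposed letter from \emph{different} words. Evaluate such a pairing by repeatedly replacing an innermost pair $LBL'^\top$ or $L^\top BL'$ by
\[
\Gamma(L,L')\,\frac{\Tr B}d\,I,
\]
and by applying $\tr$ when no letter is left. Let $\br X$ be the sum over these pairings, and extend $\br\cdot$ linearly. When every word has one letter, this is the usual planar moment formula for Gaussian matrices.

\begin{proposition}[Wick rule]\label{prop:wick}
Suppose that the letters have covariance $\Gamma$ up to $\epsilon\le1$. For every monomial $X$ with $k=O(D)$ letters,
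\[
\max_a\big|\E X_{aa}-\br X\big|\le\Lambda^{k+1}(\epsilon+d^{-1/5}).
\]
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=0$ is \eqref{eq:entries}. For $k\ge1$, let $L$ be the first letter. For each letter $L'$ of the opposite orientation in a later word, split the expression for $X$ into five parts $B_0,L,X',L',X''$. Here $X'$ and $X''$ are monomials, made of whole words and of the remaining pieces of the words containing $L$ and $L'$. With ordinary multiplication, define
\[
Z_{L'}=\sum_{x,y}(B_0)_{ax}L_{xy}X'_{yy}L'_{yx}X''_{xa}.
\]
We claim that
\begin{equation}\label{eq:sd}
\Big|\E X_{aa}-\sum_{L'}\E Z_{L'}\Big|\le\Lambda d^{-1/2}.
\end{equation}
Expand all letters into patterns. Both sides are then combinations of the same sums $S(\pi)$. It suffices to show that each non-crossing $\pi$ has the same weight on both sides.

\emph{Step 1: three regions.}
Let $\gamma=[s,t]$ be the arc spanning $L$, and let $\gamma'=[s',t']$ be a twin of $\gamma$ with $t\le s'$. Since $\pi$ is non-crossing, $s\sim t'$ and $t\sim s'$. Call these blocks $u$ and $v$, and set
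\[
J_0=\gamma\cup\gamma',\qquad J_1=[t,s'],\qquad J_2=[0,s]\cup[t',\ell].
\]
A block other than $v$ that meets $J_1$ is confined to $(t,s')$. A block other than $u$ that meets $J_2$ avoids $[s,t']$. It follows that
\begin{equation}\label{eq:regions}
\begin{gathered}
\text{no block meets both $J_1$ and $J_2$;}\\
\text{only $v$ meets both $J_0$ and $J_1$;\qquad only $u$ meets both $J_0$ and $J_2$.}
\end{gathered}
\end{equation}
In particular, two arcs contained in different regions cannot be twins.

\emph{Step 2: the twin of $\gamma$ spans a letter.}
Suppose that $\pi$ has nonzero weight in $\E X_{aa}$. By \eqref{eq:twins}, $\gamma$ has a twin $\gamma'$ in a later word. A second twin would lie in a third word, hence in $J_1$ or $J_2$, which Step~1 excludes. So $\gamma'$ is unique.

Suppose that an arc $\gamma''$ strictly contains $\gamma'$. Its left endpoint is in $J_1$ and its right endpoint is in $J_2$. Its twin belongs to a different word, and no arc strictly contains $\gamma$. That twin is therefore contained in $\gamma$, in $J_1$, or in $J_2$. The last two cases contradict the first line of \eqref{eq:regions}. In the first case, the second line forces the endpoint blocks of $\gamma''$ to be $v$ and $u$. Then $\gamma'$ and $\gamma''$ are twins in one word, which contradicts \eqref{eq:twins}.

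Hence $\gamma'$ spans a letter $L'$. The sum $Z_{L'}$ contains the same mask variables as $X_{aa}$ and fewer distinctness constraints, so $\pi$ has the same weight in it. By uniqueness of the twin, $\pi$ occurs in no other $Z_{L'}$.

\emph{Step 3: the converse.}
Suppose that $\pi$ has nonzero weight in some $\E Z_{L'}$. The constraints present in $X$ but absent from $Z_{L'}$ concern arcs in different regions. They hold automatically by Step~1. Thus $\pi$ has nonzero weight in $\E X_{aa}$, and Step~2 applies. This proves \eqref{eq:sd}.

\emph{Step 4: factorization.}
Put $z_x=\sum_yL_{xy}X'_{yy}L'_{yx}$ and $z=\br{LL'}\br{X'}$. By Cauchy--Schwarz,
\begin{align*}
\big|z_x-\br{X'}(LL')_{xx}\big|&\le\max_y\big|X'_{yy}-\br{X'}\big|\,\sqrt{(LL^\top)_{xx}(L'^\top L')_{xx}},\\
\big|Z_{L'}-z\,(B_0X'')_{aa}\big|&\le\max_x|z_x-z|\,\sqrt{(X''^\top X'')_{aa}} .
\end{align*}
Let $\epsilon'$ be the inductive error bound for monomials with at most $k-2$ letters. Lemma~\ref{lem:conc}, the covariance hypothesis, and H\"older's inequality give
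\[
\big|\E Z_{L'}-\br{LL'}\br{X'}\br{B_0X''}\big|\le\Lambda(\epsilon'+\epsilon+d^{-1/5}).
\]
Sorting pairings by the partner of $L$ gives $\br X=\sum_{L'}\br{LL'}\br{X'}\br{B_0X''}$. Together with \eqref{eq:sd}, this completes the induction.
\end{proof}

\subsection{Absence of Self-Interaction}

For a $d_1\times d_2$ matrix $X$, write $X_e=X^0_e+\xi_e(\partial X)_e$, where $X_e^0$ and $(\partial X)_e$ do not involve $\xi_e$. Then $(\CS X)_e=\xi_eX^0_e$, so
\begin{equation}\label{eq:iso}
\E(\CS X)_e^2=\E X_e^2-\E(\partial X)_e^2,\qquad (\xi\circ X-\CS X)_e=\xi_e^2(\partial X)_e .
\end{equation}
Call a $d_1\times d_2$ word \emph{divergence-free} if its number of letters is not one, or if it is $B_0LB_1$ with $B_0$ or $B_1$ centered.

\begin{lemma}\label{lem:divfree}
If $X$ is a divergence-free word with $O(D)$ letters, then each row and each column of $\partial X$ has expected squared norm at most $\Lambda d^{-1/2}$.
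\end{lemma}

\begin{proof}
By symmetry we treat rows. It suffices to consider one pattern of the word, of length $m$. The quantity $\xi_e(\partial X)_e$ is the sum over those labelings that send some arc to $e$. Hence
\[
\E\sum_y(\partial X)_{ay}^2=\E\sum_y\big(\xi_{ay}(\partial X)_{ay}\big)^2
\]
is a part of the expansion \eqref{eq:expand} of $\E(XX^\top)_{aa}$. In every partition of this part, some arc $\gamma=[s,t]\subset[0,m]$ has its endpoints in the blocks of $0$ and $m$.

Consider such a partition that is non-crossing and has nonzero weight. Then $0\sim s$ and $t\sim m$, since the other matching is crossing. Suppose that an arc $\gamma'\subset[0,m]$ is not contained in $\gamma$. Its endpoints lie in $[0,s]\cup[t,m]$. It is not a twin of $\gamma$, so one endpoint lies in a third block. That block is confined to $(0,s)$ or to $(t,m)$. Hence $\gamma'$ has no twin in $[m,2m]$, contradicting \eqref{eq:twins}.

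So $\gamma$ contains every arc of the word. The word is then $B_0LB_1$ with $\gamma$ spanning $L$, and both $B_0$ and $B_1$ are loops. One of them is centered, and Lemma~\ref{lem:walk} finishes the proof.
\end{proof}

\section{Construction of the Fixed Point}\label{sec:fp}

\subsection{The Branching Process}

Define monic polynomials by
\begin{equation}\label{eq:rec}
\chi_0=1,\quad \chi_1(s)=s,\quad \chi_{j+1}(s)=s\chi_j(s)-\beta_j\chi_{j-1}(s),\qquad
\beta_j=\begin{cases}\alpha_2,&j\text{ odd},\\ \alpha_1,&j\text{ even}.\end{cases}
\end{equation}
The odd ones are orthogonal in $L^2(\nu)$, with $\int\chi_j^2\,\mathrm d\nu=\omega^{(j+1)/2}$; see Appendix~\ref{app}. Expand $f=\sum_{j\text{ odd}}c_j\chi_j$. The $c_j$ are bounded uniformly in $d$, and $b=c_1\omega$. Set
\begin{equation}\label{eq:phi}
\phi(q)=\frac1{\sigma^2}\Big(\rho\lambda^2+c_1^2\,\omega(1-\omega)\,q+\sum_{j\ge3}c_j^2\,\omega^{(j+1)/2}q^j\Big).
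\end{equation}
This polynomial has nonnegative coefficients and $\phi(1)=1$. It is thus the generating function of a bounded offspring distribution. Lemma~\ref{lem:poly} gives $\sigma^2\phi'(1)\le b-b^2$. Since $0\le f(s)\le\min(s,\lambda)$ on the support of $\nu$,
\[
\sigma^2(1-\phi'(1))\ge\rho\lambda^2-\int f(s)(s-f(s))\,\mathrm d\nu\ge\lambda\Big(\rho\lambda-\int(s-f(s))\,\mathrm d\nu\Big).
\]
By \eqref{eq:adm}, the branching process is subcritical, uniformly for large $d$.

Let $q_n$ be the probability that its total progeny is $n$. The series $\mathsf q(z)=\sum_nq_nz^n$ is determined by
\begin{equation}\label{eq:gw}
\mathsf q(z)=z\,\phi(\mathsf q(z)).
\end{equation}
If the total progeny exceeds $D$, then the first $D$ individuals explored have at least $D$ children. Hoeffding's inequality therefore gives
\begin{equation}\label{eq:tail}
q:=\sum_{n\le D}q_n\ge1-e^{-cD},
\end{equation}
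where $c>0$ does not depend on $C_2$.

\subsection{The Series and Its Covariance}

For a $d_1\times d_2$ letter $L$, let $L^{[0]}=Q_1$, and let
\[
L^{[j]}=L_\perp\diamond L_\perp^\top\diamond L_\perp\diamond\cdots
\]
be the alternating word with $j$ letters. Define
\[
\CH(L)=\lambda E+c_1(L_\perp-\omega L)+\sum_{j\ge3}c_jL^{[j]} .
\]
Since $\tr Q_1\tr Q_2=\omega$, we have
\begin{equation}\label{eq:center}
L_\perp-\omega L=Q_1^\circ LQ_2+(\tr Q_1)\,LQ_2^\circ .
\end{equation}
Thus $\CH(L)$ is a combination of divergence-free words.

Define homogeneous matrices $A_n$ of degree $n$ in $\xi$ recursively. Let $H_0=\lambda E$, let $H_n$ be the part of degree $n$ of $\CH(A_1+\dots+A_n)$, and set
\[
A_{n+1}=\sigma^{-1}\CS H_n,\qquad A=A_1+\dots+A_D .
\]
By induction, the patterns of $A_n$ have length at most $3n-2$. The absolute values of their scalars sum to at most $C^n$. Indeed, these sums are dominated by the Taylor coefficients of the solution of $w=z\,p(w)$, for a fixed polynomial $p$ with nonnegative coefficients, and this solution is analytic at $z=0$. Hence $A_1,\dots,A_D$ and $A$ are letters.

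\begin{lemma}\label{lem:cov}
The letters $A_1,\dots,A_D$ have covariance $\Gamma(A_n,A_{n'})=q_n\mathbf 1_{\{n=n'\}}$ up to $d^{-1/5+o(1)}$. Consequently, $A$ has covariance $\Gamma(A,A)=q$ up to $d^{-1/5+o(1)}$.
\end{lemma}

\begin{proof}
Entries of different degrees are exactly orthogonal, so only $n=n'$ needs proof. Suppose that the claim holds for $A_1,\dots,A_n$ up to $\epsilon_n\le1$. In a product of two words, the only allowed pairing is the fully nested one, and it requires equal numbers of letters. For a letter $L$ with $\Gamma(L,L)=1$, the definition gives
\begin{equation}\label{eq:brackets}
\br{EE^\top}=\kappa_2\rho,\quad \br{LL^\top}=\kappa_2,\quad \br{L_\perp L^\top}=\kappa_2\omega,\quad
\br{L^{[j]}L^{[j]\top}}=\kappa_2\omega^{(j+1)/2}\ \ (j\text{ odd}).
\end{equation}
If the letters of the first word are $A_{n_1},\dots,A_{n_j}$, the bracket is multiplied by $q_{n_1}\cdots q_{n_j}$, and it vanishes unless the second word has the matching letters. Comparing with \eqref{eq:phi} and \eqref{eq:gw},
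\[
\br{H_nH_n^\top}=\kappa_2\sigma^2\,[z^n]\,\phi(\mathsf q(z))=\kappa_2\sigma^2q_{n+1}.
\]
The same computation gives $\br{H_n^\top H_n}=\kappa_1\sigma^2q_{n+1}$. These monomials have at most $2\deg f$ letters. Proposition~\ref{prop:wick}, Lemma~\ref{lem:divfree}, and \eqref{eq:iso} now give the claim for $A_{n+1}$, with $\epsilon_{n+1}\le\Lambda(\epsilon_n+d^{-1/5})$. Iterating $D$ times from $\epsilon_0=0$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fp}}

\begin{proof}
By Lemma~\ref{lem:conc}, Proposition~\ref{prop:wick}, and Lemma~\ref{lem:cov}, each short combination $X$ of monomials in $A$ used below satisfies
\begin{equation}\label{eq:local}
\max_a|X_{aa}-\br X|\le d^{-1/6}\qquad\text{with high probability}.
\end{equation}
We write the estimates for rows. Those for columns are identical, with $\kappa_1$ in place of $\kappa_2$.

\emph{Step 1: $A$ nearly solves the multilinear equation.}
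By construction, $A$ is the part of degree at most $D$ of $\sigma^{-1}\CS\CH(A)$. By \eqref{eq:brackets}, $\br{\CH(A)\CH(A)^\top}=\kappa_2\sigma^2\phi(q)$. Orthogonality of different degrees, \eqref{eq:iso}, and Lemma~\ref{lem:divfree} show that each row of $\sigma^{-1}\CS\CH(A)-A$ has expected squared norm
\[
\kappa_2(\phi(q)-q)+O(d^{-1/6})\le Ce^{-cD}.
\]
This matrix is short, so Lemma~\ref{lem:conc} gives the same bound for all rows with high probability. Next, Lemma~\ref{lem:divfree}, \eqref{eq:hyper}, and Minkowski's inequality bound each squared row norm of $\partial\CH(A)$ by $\Lambda d^{-1/2}$ in $L^{10}$. Hence $\|\partial\CH(A)\|_{2,\infty}\le d^{-1/6}$ with high probability. By \eqref{eq:iso},
\begin{equation}\label{eq:step1}
\|\sigma A-\xi\circ\CH(A)\|_{2,\infty}\le Ce^{-cD/2}.
\end{equation}

\emph{Step 2: the words $A^{[j]}$ are spectral polynomials.}
Inside any bracket, consider the ordinary product of $A^{[j]}$ with the next alternating factor, $A_\perp$ or $A_\perp^\top$. If the new letter is paired with a letter of $A^{[j]}$, it must be paired with the last one. Otherwise the letters in between would be paired within one word. Such a pair contributes the factor $q\beta_j$ and leaves $A^{[j-1]}$. The remaining pairings are exactly those allowed for $A^{[j+1]}$.

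This is the recurrence \eqref{eq:rec} with $\beta_j$ replaced by $q\beta_j$. Inside a bracket we may therefore replace $A^{[j]}$ by $q^{j/2}\chi_j(A_\perp/\sqrt q)$, where powers are alternating ordinary products and the zeroth power is $Q_1$. We have $\br{Q_1}=\kappa_2\alpha_1$ and $\br{A^{[j]}}=0$ for even $j\ge2$. Since the $\chi_j$ are the orthogonal polynomials of the measure $\nu_1$ in Appendix~\ref{app}, it follows that
\begin{equation}\label{eq:mom}
\br{(A_\perp A_\perp^\top)^k}=\kappa_2\,q^k\int s^{2k}\,\mathrm d\nu,\qquad k\ge1 .
\end{equation}
Put $R=f(A_\perp)-\sum_jc_jA^{[j]}$. Then
\[
\br{RR^\top}=\kappa_2\int\Big(f(\sqrt q\,s)-\sum_jc_jq^{j/2}\chi_j(s)\Big)^2\mathrm d\nu\le C(1-q)^2 .
\]
By \eqref{eq:tail} and \eqref{eq:local}, $\|R\|_{2,\infty}\le Ce^{-cD}$ with high probability.

\emph{Step 3: removal of large singular values.}
Put $R'=f(A_\perp)-W$. For $s\ge0$,
\[
(f-\bar f)(s)^2\le f(s)^2(s/s_0)^{2D}.
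\]
The right side is a polynomial in $s^2$ of degree $O(D)$. Evaluated at $A_\perp A_\perp^\top$, it dominates $R'R'^\top$ in the positive semidefinite order. By \eqref{eq:local} and \eqref{eq:mom}, with high probability,
\[
\|R'\|_{2,\infty}^2\le C(s_+/s_0)^{2D}+d^{-1/6}.
\]

\emph{Step 4: conclusion.}
Since $b=c_1\omega$, we have $H=\CH(A)+R-R'$. The mask is bounded, so \eqref{eq:step1} and the bounds on $R,R'$ give
\[
\|\sigma A-\xi\circ H\|_{2,\infty}\le Ce^{-c'D},
\]
with $c'>0$ independent of $C_2$. Taking $C_2>C_1/c'$ proves \eqref{eq:fp}.

The monomial $AE^\top$ has one letter, so its bracket is zero. By \eqref{eq:local}, $d^{-1}\langle E,A\rangle\to0$. By \eqref{eq:local} and \eqref{eq:mom}, $d^{-1}\Tr(A_\perp A_\perp^\top)^k-\int s^{2k}\,\mathrm d\nu\to0$ for each fixed $k\ge1$. The function $s-\bar f(s)$ is nonnegative on $[0,\infty)$, vanishes at zero, grows linearly, and is continuous on $[0,s_0)$. The method of moments now gives the second limit in \eqref{eq:se}.
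\end{proof}

\section{Injectivity on the Tangent Space}\label{sec:inj}

We regard $\Pi$ and $\CP_\Omega$ as matrices indexed by entries. Let $\Xi$ be the operator $X\mapsto\xi\circ X$, and put $\Psi=\Pi-\tau I$. By \eqref{eq:center},
\begin{equation}\label{eq:psi}
\Psi X=-Q_1^\circ XQ_2-(\tr Q_1)\,XQ_2^\circ .
\end{equation}

\begin{lemma}\label{lem:ladder}
With high probability, $|((\Psi\Xi)^{k-1}\Psi)_{ee}|\le d^{-1/5}$ for all entries $e$ and all $1\le k\le3D$.
\end{lemma}

\begin{proof}
The square of this quantity is a sum over sequences of entries $e_0,\dots,e_{2k}$ with $e_0=e_k=e_{2k}=e$. Each other position $t$ carries the factor $\xi_{e_t}$. Expand each $\Psi$ by \eqref{eq:psi}. Every term is the product of a closed walk on rows and a closed walk on columns, and at each step one of the two coefficients is centered.

Let $\pi_1,\pi_2$ be the partitions induced by the row and column labels. The expectation is a sum of at most $\Lambda$ terms $c(\pi_1,\pi_2)S(\pi_1)S(\pi_2)$. The weight is at most $C^k$, and it vanishes if the common refinement of $\pi_1$ and $\pi_2$ has a singleton. If both partitions are non-crossing, so is their common refinement. A non-crossing partition has a block that is an interval. If there is no singleton, some step is therefore a loop in both walks, and so is a centered loop in one of them.

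Lemma~\ref{lem:walk} now bounds the second moment by $\Lambda d^{-1/2}$. The claim follows from \eqref{eq:hyper} with $m=100$ and a union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Choose $\delta_0\in(\lim\tau,\delta)$ and $\veps=\delta-\delta_0$. Couple $\Omega$ to contain independent sets $\Omega_0,\Omega_1$ of densities $\delta_0,\veps$, and let $\xi$ be the mask of $\Omega_0$. Put $\mathcal K=\Pi(I-\CP_{\Omega_0})\Pi$.

The operator $\Psi^2$ is an affine function of $\Psi$, and $\Xi^2$ is an affine function of $\Xi$. Using only these two relations, we can write
\[
\mathcal K^D=a_0I+a_1\Xi+\sum_wa_ww,\qquad \sum_w|a_w|\le C^D,
\]
where $w$ runs over alternating products of $\Psi$ and $\Xi$ with between $1$ and $3D$ factors $\Psi$.

The same identity holds for free projections $\mathsf p,\mathsf p'$ of traces $\tau$ and $1-\delta_0$, in place of $\Pi$ and $I-\CP_{\Omega_0}$. There $I$ and $\Xi$ are orthonormal for the trace inner product, and orthogonal to every $w$. Hence $|a_0|,|a_1|\le\|\mathsf p\mathsf p'\mathsf p\|^D$. The two traces sum to less than one, so \cite[Example~3.6.7]{VDN} gives
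\[
\|\mathsf p\mathsf p'\mathsf p\|=\Big(\sqrt{\tau\delta_0}+\sqrt{(1-\tau)(1-\delta_0)}\Big)^2\le\theta
\]
for a constant $\theta<1$ and all large $d$. By Lemma~\ref{lem:ladder}, $\max_e(\mathcal K^D)_{ee}\le C\theta^D$ with high probability.

Let $N\subset T$ be spanned by the eigenvectors of $\mathcal K$ with eigenvalue above $\sqrt\theta$, and let $\Pi_N$ be the projection onto $N$. For $C_2$ large,
\[
\max_e(\Pi_N)_{ee}\le C\theta^{D/2}\le(\log d)^{-2}.
\]
Condition on $\Omega_0$. The operator $\Pi_N\CP_{\Omega_1}\Pi_N$ is a sum of independent positive semidefinite matrices of norm at most $(\log d)^{-2}$, and its mean is $\veps\Pi_N$. By the matrix Chernoff inequality \cite[Theorem~1.1]{Tropp}, it dominates $\frac\veps2\Pi_N$ except with probability $d^2\exp(-\veps\log^2d/8)$.

Decompose $Z\in T$ as $Z_0+Z_1$, with $Z_0\in N$ and $Z_1\perp N$. Then
\[
\|\CP_{\Omega_0}Z\|_\F^2=\langle Z,(I-\mathcal K)Z\rangle\ge(1-\sqrt\theta)\|Z_1\|_\F^2,\qquad
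\|\CP_{\Omega_1}Z\|_\F\ge\sqrt{\veps/2}\,\|Z_0\|_\F-\|Z_1\|_\F .
\]
Both $\|Z_0\|_\F$ and $\|Z_1\|_\F$ are therefore at most $C\|\CP_\Omega Z\|_\F$.
\end{proof}

\section{From Approximate to Exact Certificates}\label{sec:exact}

Least squares on $\Omega_0$ can remove the tangent component of an error, but it controls only the Frobenius norm of the correction. It does control the operator norm when the error has small independent centered entries. We use the two additional sets to bring the error into that form.

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Put $\eta_0=1/(\mu\log^2d)$ and $\zeta^{(i)}_e=1-\veps^{-1}\mathbf 1_{\{e\in\Omega_i\}}$. These variables are independent, centered, and bounded. All bounds below hold with high probability.

\emph{Step 1: a small operator norm.}
Let
\[
Y_1=Y_0-\veps^{-1}\CP_{\Omega_1}R_0=E+W_0+R_1,\qquad R_1=\zeta^{(1)}\circ R_0 .
\]
The entries of $R_1$ are independent, centered, and bounded by $C\eta_0$. Their variances sum to at most $C\eta_0^2$ in each row and column. The matrix Bernstein inequality \cite[Theorem~1.6]{Tropp} gives $\|R_1\|_\op\le C\eta_0\log d$.

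\emph{Step 2: small entries.}
Let $R_2=\omega^{-1}\Psi R_1$. Since $\Pi\Psi=\omega\Pi$, we have $\Pi R_2=\Pi R_1$. By \eqref{eq:psi}, $\|R_2\|_\op\le C\|R_1\|_\op$. For $e=(x,y)$, the same formula and Assumption~\ref{ass:inc} give
\[
\sum_{e'}\Psi_{ee'}^2(R_0)_{e'}^2\le\frac{2\mu^2}d\Big(\sum_{y'}(Q_2)_{y'y}^2\sum_{x'}(R_0)_{x'y'}^2+\sum_{y'}(R_0)_{xy'}^2\Big)\le\frac{4\mu^2\eta_0^2}d .
\]
Hoeffding's inequality and a union bound yield $\|R_2\|_{\max}\le C\mu\eta_0\sqrt{\log d/d}$.

\emph{Step 3: independent entries.}
Let
\[
Y_2=Y_1-\veps^{-1}\CP_{\Omega_2}R_2=E+W_0+(R_1-R_2)+R_3,\qquad R_3=\zeta^{(2)}\circ R_2 .
\]
Conditionally on $\Omega_1$, the entries of $R_3$ are independent, centered, and bounded by $C\|R_2\|_{\max}$.

\emph{Step 4: exact correction.}
Let $\mathcal L=\CP_{\Omega_0}(\Pi\CP_{\Omega_0}\Pi)^{-1}\Pi$, with the inverse taken on $T$. This operator is deterministic, satisfies $\Pi\mathcal L=\Pi$, and has norm at most $c_0^{-1}$ with respect to the Frobenius norm. Set
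\[
Y=Y_2-\mathcal LR_3=E+W_0+(R_1-R_2)+(I-\mathcal L)R_3 .
\]
Then $Y$ is supported on $\Omega_0\cup\Omega_1\cup\Omega_2$, and $\Pi Y=E$.

For fixed unit vectors $u,v$, the variable $u^\top[(I-\mathcal L)R_3]v$ is a linear form in the entries of $R_3$ whose coefficient vector has norm at most $1+c_0^{-1}$. It is therefore conditionally sub-Gaussian with parameter $C\|R_2\|_{\max}$. A union bound over $\frac14$-nets of the two unit spheres, which have at most $9^{d_1+d_2}$ pairs of points, gives
\[
\|(I-\mathcal L)R_3\|_\op\le C\sqrt d\,\|R_2\|_{\max}\le C\mu\eta_0\sqrt{\log d}.
\]
Altogether, $\|Y_\perp\|_\op\le1-c_0+C/\log d<1$.
\end{proof}

\section{Discussion and Future Directions}\label{sec:disc}

At proportional rank, a randomly chosen entry of a strongly incoherent matrix is worth exactly one Gaussian measurement to nuclear-norm minimization. The agreement concerns exact recovery and uses no randomness other than the mask.

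We have not treated ranks $r=o(d)$. Formula \eqref{eq:threshold} suggests a threshold of $(2+o(1))\,r(d_1+d_2+\sqrt{d_1d_2})$ observations once $r$ exceeds a large power of $\log d$. In that regime the mask variables are unbounded, and the corrections in Section~\ref{sec:exact} need polynomial accuracy. Lemma~\ref{lem:walk} would have to be strengthened to gain a small factor for each independent crossing. A bound of that kind could also help to estimate the width of the transition window, which we do not determine.

Assumption~\ref{ass:inc} requires nearly equal leverage scores. Some condition of this kind is necessary: if a coordinate vector lies in the column space of $M$, then $\CP_\Omega$ is not injective on $T$ unless that whole row is observed. For bounded but unequal leverage scores, we expect the scalars in Section~\ref{sec:se} to become row and column profiles, and the threshold to change. The assumption also excludes positive semidefinite matrices, for which $E$ has a large diagonal. Symmetric completion and the exact risk under noise remain open.

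\appendix

\section{Analytic Bounds}\label{app}

For $i=1,2$, let $\nu_i$ be the symmetric probability measure on $\R$ obtained by symmetrizing $\nu/\alpha_i$ and placing any remaining mass at zero. These are the symmetrized Marchenko--Pastur laws. It is classical that the monic orthogonal polynomials of $\nu_1$ are the $\chi_j$ in \eqref{eq:rec}, with $\int\chi_j^2\,\mathrm d\nu_1=\beta_1\cdots\beta_j$. For odd $j$, this gives $\int\chi_j^2\,\mathrm d\nu=\omega^{(j+1)/2}$. The monic orthogonal polynomials $\tilde\chi_j$ of $\nu_2$ are obtained by exchanging $\alpha_1$ and $\alpha_2$.

\begin{lemma}\label{lem:poly}
If $f=\sum_{j\text{ odd}}c_j\chi_j$ satisfies $0\le f'\le1$ on $[-s_+,s_+]$, then
\[
\sum_jj\,c_j^2\,\omega^{(j+1)/2}\le c_1\omega .
\]
\end{lemma}

\begin{proof}
Write $\chi_j(x)=\det(xI-J)$, where $J$ is the $j\times j$ symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{\beta_1},\dots,\sqrt{\beta_{j-1}}$. Change the diagonal entries of $yI-J$ from $y$ to $x$, one at a time. For odd $j$, the sequence $\beta_{j-1},\beta_{j-2},\dots$ begins with $\alpha_1$, so this gives
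\[
\frac{\chi_j(x)-\chi_j(y)}{x-y}=\sum_{i=0}^{j-1}\chi_i(x)\,\tilde\chi_{j-1-i}(y).
\]
The products $\chi_i(x)\tilde\chi_k(y)$ are orthogonal in $L^2(\nu_1\otimes\nu_2)$. When $i+k$ is even, their squared norm is $\omega^{(i+k)/2}$. Hence $\Delta(x,y)=(f(x)-f(y))/(x-y)$ satisfies
\[
\iint\Delta\,\mathrm d\nu_1\mathrm d\nu_2=c_1,\qquad
\iint\Delta^2\,\mathrm d\nu_1\mathrm d\nu_2=\sum_jj\,c_j^2\,\omega^{(j-1)/2}.
\]
Since $0\le\Delta\le1$, the second integral is at most the first.
\end{proof}

\end{document}
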